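# Macroscopic cycles in the interacting Bose gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the random permutation in the Feynman–Kac representation of a continuum Bose gas with a weak repulsive pair interaction, in dimension $d\ge3$. Temperature, chemical potential and coupling constant are fixed while the volume tends to infinity. We prove that cycles of length proportional to the volume occur, and that the fraction of particles outside them is at most of the order of the coupling constant. The proof rests on a theorem about random circuit decompositions of directed multigraphs.

## 1. Introduction

A uniform permutation of $n$ indices puts on average a proportion $\varepsilon$ of them into cycles shorter than $\varepsilon n$. Betz, Schäfer and Zeindler [BSZ] describe how drastically the picture changes when long cycles are forbidden. Much of the interest in non-uniform models of this kind goes back to Feynman [Fe]. He wrote the partition function of a Bose gas as a sum over permutations and proposed that the superfluid transition is the appearance of long cycles. The mathematical problem is to show that an *interacting* gas has such cycles in the thermodynamic limit; see [U].

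Long cycles are known for the ideal gas [S1], for mean-field models [BCMP, DMP], and for models in which the interaction is replaced by cycle weights [BU1, BU2, EP]. None of these models has a spatial pair interaction between trajectories. Reflection positivity gives macroscopic loops for a lattice gas whose interaction depends on total occupation times [QT], and for certain lattice permutations [KTW]. The equal-time interaction of the Bose gas is not of this form. Related problems have been solved for the interchange process in $d\ge5$ [ES] and the quantum Heisenberg ferromagnet [O]. Sütő has circulated preprints on potentials of positive type [S2]; we know of no independent verification and do not use them.

We treat the Bose gas itself. Fix a positive temperature, a positive chemical potential, and a pair potential $\lambda v$ with $\lambda$ small but independent of the volume. The particle density is then of order $1/\lambda$. We show that the density of particles in cycles shorter than $\varepsilon$ times the volume is at most $C(1+\varepsilon)$, uniformly in $\lambda$. Up to the constant, this is what happens in the ideal gas. To our knowledge, it is the first proof of macroscopic cycles for a Bose gas with a short-range pair interaction in the thermodynamic limit.

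The proof has two parts. After a suitable conditioning, the permutation becomes a uniform decomposition of a directed multigraph into circuits. We then reveal the circuits that avoid a few random marks, and control this exploration by a supermartingale built from determinants.

Several ingredients have precedents.

- The determinant identity is a form of the BEST theorem [AB]; compare [AK]. The exploration resembles Wilson's algorithm [W].
- The supermartingale is an analogue of the protected Ward identities of [DSZ].
- The counting of binary trees follows [R].
- We associate the use of marked loops together with sparse test sets with [O].
- The conditioning combines minorisation of the heat kernel with auxiliary variables as in [EdS].

Section 2 contains the statements. Section 3 develops the exploration and its main estimate. Section 4 proves the theorems.

## 2. Main results

### 2.1. Notation and standing assumptions

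Fix $d\ge3$ and $\beta,\mu>0$. Let $v:\mathbb R^d\to[0,\bar v]$ be even and measurable, zero for $|x|>R$, and bounded below by a positive constant near the origin. For a large integer $L$ and $0<\lambda\le1$, consider bosons on $\Lambda=(\mathbb R/L\mathbb Z)^d$ with Hamiltonian
$$H=-\sum_i\Delta_i+\lambda\sum_{i<j}v(x_i-x_j).$$

Let $W^t_{x,y}$ be the Brownian bridge measure with total mass $e^{t\Delta}(x,y)$. A configuration consists of $N\ge0$, a permutation $\sigma\in S_N$, points $x_1,\dots,x_N$, and paths $\omega_i$ of duration $\beta$ from $x_i$ to $x_{\sigma(i)}$. We call these paths *legs*. The Feynman–Kac measure is
$$\mathbb P=\frac1\Xi\,\frac{e^{\beta\mu N}}{N!}\,e^{-\lambda\sum_{i<j}U_{ij}}\prod_{i=1}^N dx_i\,W^\beta_{x_i,x_{\sigma(i)}}(d\omega_i),\qquad U_{ij}=\int_0^\beta v(\omega_i(s)-\omega_j(s))\,ds. \tag{2.1}$$
Here $\Xi=\operatorname{Tr}e^{-\beta(H-\mu N)}$, see [G]. It is finite because the interaction grows quadratically in $N$.

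Write $N_\ell$ for the number of indices in cycles of $\sigma$ of length at most $\ell$, and $\ell_1$ for the length of the longest cycle. Positive constants $c,C$ may change from line to line. They depend only on $d,\beta,\mu,v$, and in statements about multigraphs only on $d$.

### 2.2. Cycles of the Bose gas

**Theorem 2.1.** *There is $\lambda_0>0$ such that the following holds for all $0<\lambda\le\lambda_0$.*

*(a) For large $L$, we have $c/\lambda\le L^{-d}\,\mathbb E[N]\le C/\lambda$.*

*(b) For every $\varepsilon>0$,*
$$\limsup_{L\to\infty}L^{-d}\,\mathbb E\big[N_{\varepsilon L^d}\big]\le C(1+\varepsilon).$$

*(c) For every $u>0$,*
$$\limsup_{L\to\infty}\mathbb P\big[\ell_1\le uL^d/\lambda\big]\le 3e^{-c/u}.$$

**Remark.**

(1) By (a) and (b), the fraction of particles in cycles shorter than $u\,\mathbb E[N]$ is $O(u+\lambda)$. For the ideal gas at a density $\rho$ above the critical density $\rho_c$, the limit in (b) equals $\rho_c+\min\{\varepsilon,\rho-\rho_c\}$ [S1, BU1].

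(2) By (c), $\mathbb P[\ell_1\le\alpha(L)]\to0$ whenever $\alpha(L)=o(L^d)$. Thus the conditioning of [BSZ] is singular for the interacting gas too.

(3) We do not prove the Poisson–Dirichlet law or off-diagonal long-range order. Hard cores and temperatures near the critical one are not covered.

### 2.3. Random circuits

A finite directed multigraph, with loops allowed, is *balanced* if in-degree and out-degree agree at every vertex. A *pairing* is a choice, at every vertex, of a bijection from incoming to outgoing edges. It defines a permutation of the edges, whose cycles we call *circuits*.

Let the vertex set be $(\mathbb Z/L\mathbb Z)^d$, with unit vectors $\mathbf e_1,\dots,\mathbf e_d$, and fix $n\in\mathbb N$. A site $x$ is *rich* if, for each $i$, at least $n$ edges go from $x$ to $x+\mathbf e_i$. At every rich site, select $n$ of these edges for each $i$. The selected edges form the *backbone*. There is no restriction on the other edges.

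**Theorem 2.2.** *For $d\ge3$ there are $n_0$ and $\eta_0>0$ with the following property. Let $n\ge n_0$ and $\eta\le\eta_0$. For each large $L$, let $\mathcal G$ be a random balanced multigraph such that*
$$\mathbb P[\text{no site of }A\text{ is rich}]\le\eta^{|A|}\quad\text{for every set }A\text{ of sites}. \tag{2.2}$$
*Given $\mathcal G$ and its backbone, choose a pairing uniformly. Then, for all $\varepsilon,u>0$:*

*(a) The expected number of backbone edges in circuits with at most $\varepsilon L^d$ edges is at most $C(1+\varepsilon+\eta n)L^d$ for large $L$.*

*(b) The probability that no circuit has more than $unL^d$ edges is at most $3e^{-c/u}+o(1)$ as $L\to\infty$.*

## 3. Determinants and the exploration of circuits

In this section $\mathcal G$ and its backbone are fixed. An edge $e$ goes from $e^-$ to $e^+$. For real weights $z=(z_e)$ and a set $\gamma$ of edges, put $z(\gamma)=\prod_{e\in\gamma}z_e$. Matrices are indexed by the vertices of positive degree.

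**Lemma 3.1.** *For a uniform pairing of a balanced multigraph,*
$$\mathbb E\prod_{\text{circuits }\gamma}(1-z(\gamma))=\frac{\det\Delta_z}{\prod_x\deg x},\qquad \Delta_z(x,y)=\deg(x)1_{\{x=y\}}-\sum_{e:\,x\to y}z_e .$$

*Proof.* The product equals $\det(1-Z\Pi)$, where $\Pi$ is the permutation matrix on edges and $Z=\operatorname{diag}(z)$. Let $P=\mathbb E\Pi$, and consider a principal minor of $\Pi$.

If two of its rows belong to edges with the same head, exchanging their partners changes its sign. Its mean is then zero, as is the corresponding minor of $P$. Otherwise its rows are independent, and its mean is again the minor of $P$.

Hence $\mathbb E\det(1-Z\Pi)=\det(1-ZP)$. Since $P(e,f)=1_{\{e^+=f^-\}}/\deg(e^+)$, the identity $\det(1-AB)=\det(1-BA)$ finishes the proof. ∎

### 3.1. The exploration

Mark each edge $e$ independently with probability $1-z_e$, where for now $z\in(0,1]^E$. A circuit without marks is *dead*. Enumerate the edges as $e_1,e_2,\dots$ and put $E_t=\{e_1,\dots,e_t\}$.

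Suppose that the dead circuits contained in $E_t$ have been revealed. We ask whether $e_{t+1}$ lies on a dead circuit contained in $E_{t+1}$. If it does not, we increase $t$. If it does, we reveal this circuit one edge at a time, starting with $e_{t+1}$, and increase $t$ when it closes. Each step reveals at most one edge.

A *state* $\xi$ consists of $t$, the completed circuits, and possibly an unfinished path. Let $p(\xi)$ be the probability that the pairing contains these circuits and this path, and let $z(\xi)$ be the product of the weights of their edges. We only consider states with $p(\xi)>0$.

Form $\mathcal H(\xi)$ by deleting the completed circuits and replacing the unfinished path by a single edge $e_*$. This multigraph is balanced. Given that the pairing contains the revealed pieces, it induces a uniform pairing of $\mathcal H(\xi)$.

Let $\Delta$ be the matrix of Lemma 3.1 for $\mathcal H(\xi)$, with weight $z_e$ on the unrevealed edges of $E_t$ and weight zero on all others. The exploration reaches $\xi$ with probability $p(\xi)z(\xi)R_z(\xi)$, where
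$$R_z(\xi)\prod_x\deg x=\begin{cases}\det\Delta&\text{if there is no unfinished path},\\ \operatorname{adj}(\Delta)(e_*^+,e_*^-)&\text{otherwise.}\end{cases} \tag{3.1}$$
The first case is Lemma 3.1. For the second, subtract the identity of Lemma 3.1 with weight $1$ on $e_*$ from the one with weight $0$.

We use (3.1) to define $R_z$ for all real $z$. It has three properties.

**(R1)** If $\xi'$ runs over the possible next states, then
$$R_z(\xi)=\sum_{\xi'}\frac{p(\xi')}{p(\xi)}\,z(\xi'\setminus\xi)\,R_z(\xi').$$
Here $z(\xi'\setminus\xi)$ is the weight of the newly revealed edge, or $1$ if there is none. For $z\in(0,1]^E$ this is the law of total probability, and both sides are polynomials in $z$.

**(R2)** $R_z(\xi)$ is jointly affine in the weights of the edges leaving any one vertex, because these enter only one row of $\Delta$.

**(R3)** Suppose that $0\le z\le\bar z$, put $\bar z_{e_*}=1$, and assume that
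$$\mathcal Q(f)=\sum_{e\in\mathcal H(\xi)}\Big(\tfrac12f(e^-)^2+\tfrac12f(e^+)^2-\bar z_ef(e^-)f(e^+)\Big)\ge0\quad\text{for all }f.$$
Then $R_z(\xi)\ge0$. In particular, this holds if $0\le z\le1$.

To prove (R3), let $\mathsf D$ be the degree matrix and $\bar{\mathsf A}$ the adjacency matrix weighted by $\bar z$. By balance, $\mathcal Q(f)=\langle f,(\mathsf D-\bar{\mathsf A})f\rangle$. Testing with a Perron vector shows that $\mathsf D^{-1}\bar{\mathsf A}$ has spectral radius at most $1$. The same then holds with $\mathsf A=\mathsf D-\Delta$ in place of $\bar{\mathsf A}$, since $0\le\mathsf A\le\bar{\mathsf A}$. For $r<1$, the matrix $\mathsf D-r\mathsf A$ therefore has positive determinant and an entrywise nonnegative inverse. Let $r\to1$.

### 3.2. Safe sites

Put $\delta=10^{-4}/d$, and let $m_0$ be a large integer depending only on $d$. Let $K$ be maximal with $m_0^KK!\le L$. Set $m_k=m_0k$ for $1\le k<K$ and $m_K=\lfloor L/(m_1\cdots m_{K-1})\rfloor$. Then $m_0k\le m_k\le m_0^2k(k+1)$, and we may assume $\sum_{k\ge1} m_k^{-d}\le\delta/(2d)$.

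Fix a cube $B$ of side $m_1\cdots m_K$. Its volume satisfies $V\sim L^d$. A $0$-*box* is a site of $B$. A $k$-*box* is a cube consisting of $m_k^d$ boxes of level $k-1$, its *children*. The only $K$-box is $B$.

Suppose that some sites are declared *faulty*. We use the following terms.

- A $0$-box is *bad* if it is faulty. A $k$-box is *bad* if at least two of its children are bad.
- A site is *safe* if no box containing it is bad.
- A set $A\subset B$ is *sparse* if every $k$-box contains at most $2^k$ of its points.

Let $\mathcal E(f)$ be the sum of $(f(x)-f(y))^2$ over neighbouring safe sites of $B$.

**Lemma 3.2.** *If $B$ is not bad, at most $\delta V/(2d)$ sites are unsafe. For every sparse set $A$ of safe sites and every $f$,*
$$\sum_{x\in A}f(x)^2\le C_1\mathcal E(f)+\frac{4|A|}{V}\sum_{x\text{ safe}}f(x)^2 .$$

*Proof.* Call a box safe if it contains a safe site. All children of a safe box but at most one are safe, which gives the first claim.

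We need two standard inequalities. For a function $g$ on a lattice cube of side $m$, with $d\ge3$, the squared difference between any value and the mean is at most $C$ times the Dirichlet energy. For two adjacent cubes, the squared difference of the means is at most $Cm^{2-d}$ times the energy on their union. The first inequality is the boundedness of effective resistances, and the second is the Poincaré inequality.

Both remain true if one vertex is removed from each cube. Indeed, give each missing vertex the value at a remaining neighbour. This changes the energy by a bounded factor, since deleting two vertices does not disconnect a box of side at least $3$. It changes a mean by at most $Cm^{-d}$ times the square root of the energy.

For a safe box $b$, define $f_b$ recursively as the average over its safe children. Write $\mathcal E_S$ for the part of $\mathcal E(f)$ inside $S$. Applying the second inequality at each level gives, for adjacent safe $k$-boxes,
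$$(f_b-f_{b'})^2\le\prod_{j=1}^k(Cm_j^{2-d})\,\mathcal E_{b\cup b'}\le8^{-k}\mathcal E_{b\cup b'},$$
provided $m_0$ is large. By the first inequality, a safe child $b'$ of a safe $k$-box $b$ then satisfies $(f_{b'}-f_b)^2\le C8^{-k}\mathcal E_b$.

Telescope $f(x)-f_B$ along the boxes containing $x$. Sparseness and Minkowski's inequality give
$$\|f-f_B\|_{\ell^2(A)}\le\sum_k\big(C\,2^k8^{-k}\mathcal E(f)\big)^{1/2}\le C\mathcal E(f)^{1/2}.$$
Finally, $f_B$ is an average over the safe sites with weights at most $V^{-1}\prod_k(1-m_k^{-d})^{-1}\le2/V$. Hence $f_B^2\le2V^{-1}\sum_{x\text{ safe}}f(x)^2$. ∎

### 3.3. The main estimate

From now on we discard from the backbone the $o(L^d)$ edges that start outside $B$. Fix $h>0$ and put $\kappa_0=h/V$. We run the exploration with the weights $z^0$, equal to $1-\kappa_0$ on the backbone and to $1$ elsewhere.

Initially, the faulty sites are those that are not rich. During the exploration, a safe site becomes faulty as soon as at least $n/2$ of the backbone edges leaving it have been revealed. The set of safe sites therefore decreases with time.

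Let $T$ be the first step at which more than $\delta nV$ backbone edges have been revealed, or the last step if this never happens. Let $D_x$ count the backbone edges leaving $x$ that are revealed, up to time $T$, in steps at whose beginning $x$ is safe. Put $D_A=\sum_{x\in A}D_x$ and $\tau_0=\min\{1/8,\,1/(36dC_1)\}$.

**Proposition 3.3.** *Let $n\ge2/\delta$ and let $L$ be large. Let $A$ be sparse, $0<\tau\le\tau_0$, and $\kappa=\max\{\kappa_0,\,72d\tau|A|/V\}$. Then*
$$\mathbb E\big[(1+\tau)^{D_A}\big]\le2^{|A|}\exp\big(4\delta nV(\kappa-\kappa_0)\big).$$

*Proof.* Since $|A|\le2^K=o(V)$, we may assume $\kappa\le1/4$. For $A'\subset A$ and $w\ge0$, define weights $z[A',w]$ as follows. They equal $1-\kappa+w$ on backbone edges leaving $A'$, $1-\kappa$ on the other backbone edges, and $1$ elsewhere.

Let $\xi_i$ be the state after $i$ steps, and let $A_i$ be the set of sites of $A$ that are then safe. We claim that
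$$R_z(\xi)\ge0\quad\text{if }0\le z\le z[A_i,2\tau]\text{ and }\xi\text{ is }\xi_i\text{ or a possible next state.} \tag{3.2}$$
In such a state, every site that is safe at step $i$ still has at least $n/3$ unrevealed backbone edges in each direction $\mathbf e_j$. For $\kappa+w\le1/2$ and real $a,b$,
$$\tfrac12(a^2+b^2)-(1-\kappa+w)ab\ge\tfrac14(a-b)^2+\big(\tfrac\kappa2-\tfrac{3w}2\big)a^2 .$$
Therefore, with $\bar z=z[A_i,2\tau]$,
$$\mathcal Q(f)\ge\frac n{12}\mathcal E(f)+\frac{\kappa n}6\sum_{x\text{ safe}}f(x)^2-3d\tau n\sum_{x\in A_i}f(x)^2 .$$
This is nonnegative by Lemma 3.2 and the choice of $\tau_0$ and $\kappa$. Now (R3) gives (3.2).

By (R2), the value of $R$ with $w=\tau$ at a given site is the mean of its values with $w=0$ and $w=2\tau$ at that site. Together with (3.2) this shows, for the same states $\xi$ and all $A'\subset A_i$, that
$$R_{z[A_i,\tau]}(\xi)\ge2^{-|A_i\setminus A'|}R_{z[A',\tau]}(\xi). \tag{3.3}$$

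Write $z^i=z[A_i,\tau]$ and define
$$M_i=2^{-|A\setminus A_i|}\,\frac{R_{z^i}(\xi_i)}{R_{z^0}(\xi_i)}\prod_{j<i}\frac{z^j(\xi_{j+1}\setminus\xi_j)}{z^0(\xi_{j+1}\setminus\xi_j)},$$
where $z^0$ in the denominators always denotes the fixed weights of the exploration. The probability of a step from $\xi$ to $\xi'$ is
$$\frac{p(\xi')}{p(\xi)}\,z^0(\xi'\setminus\xi)\,\frac{R_{z^0}(\xi')}{R_{z^0}(\xi)}.$$
Apply (3.3) with $A'=A_{i+1}$, and then (R1). This shows that $(M_i)$ is a nonnegative supermartingale. Next states of probability zero cause no difficulty, since by (3.2) they contribute nonnegative terms to (R1). In the initial state $R=1$, so $\mathbb E M_T\le1$.

It remains to bound $M_T$ from below. Put $\theta=(1-\kappa)/(1-\kappa_0)\ge e^{-2(\kappa-\kappa_0)}$. The product in $M_T$ is at least $(1+\tau)^{D_A}\theta^{\delta nV+1}$.

At each site, the backbone weight $1-\kappa$ is a convex combination of $1-\kappa_0$ and $0$, with coefficient $\theta$ for the former. So (R2) and (R3), applied site by site, give $R_{z[\emptyset,\tau]}\ge\theta^VR_{z^0}$. Using (3.3) with $A'=\emptyset$, we obtain
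$$M_T\ge2^{-|A|}(1+\tau)^{D_A}\theta^{V+\delta nV+1}.$$
The claim follows because $V+1\le\delta nV$. ∎

## 4. Proofs of the main results

### 4.1. Proof of Theorem 2.2

We first bound the faulty set at time $T$. For sparse $A$, Proposition 3.3 with $\tau=\tau_0$ and Markov's inequality give
$$\mathbb P\big[D_x\ge n/2\text{ for all }x\in A\,\big|\,\mathcal G\big]\le\big(2e^{-\tau_0n/4+288d\delta\tau_0n}\big)^{|A|}\le\big(2e^{-\tau_0n/5}\big)^{|A|}.$$
Subsets of sparse sets are sparse. By (2.2), the probability that all of $A$ is faulty is therefore at most $\zeta^{|A|}$, where $\zeta=\eta+2e^{-\tau_0n/5}$.

In a bad $k$-box, choose two bad children, then two bad children of each, and so on. This produces a sparse set of $2^k$ faulty sites. The number of possible outcomes is at most
$$\prod_{j=1}^km_j^{2d\,2^{k-j}}\le\Gamma^{2^k},$$
where $\Gamma$ depends only on $d$. Choose $n_0$ and $\eta_0$ so that $\Gamma\zeta\le1/2$. Then, at time $T$,
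$$\mathbb P[B\text{ is bad}]\le2^{-2^K}=o(1),\qquad \mathbb P[x\text{ is unsafe}]\le2\Gamma\zeta. \tag{4.1}$$

Let $D$ be the number of backbone edges revealed by time $T$. Then
$$D\le\sum_xD_x+dn\,\#\{\text{unsafe sites at time }T\}. \tag{4.2}$$
Put $C_2=\max\{72d,1/\tau_0\}$. If $\tau=h/(C_2|A|)$ and $h\le|A|$, then Proposition 3.3 applies with $\kappa=\kappa_0$.

*Proof of (a).* Take $h=1/(1+\varepsilon)$ and $A=\{x\}$. Then $\mathbb E(1+\tau)^{D_x}\le2$, so $\mathbb ED_x\le1/\tau=C_2(1+\varepsilon)$. By (4.1) and (4.2),
$$\mathbb ED\le C(1+\varepsilon+\eta n)V.$$
If $D\le\delta nV$, the exploration is complete at time $T$. In every case, the number of backbone edges in dead circuits is thus at most $(1+d/\delta)D$. For large $L$, a circuit with at most $\varepsilon L^d$ edges is dead with probability at least $1/4$. This proves (a).

*Proof of (b).* Take $h=1/(6dun)$, $j=\lceil h\rceil$ and $\tau=h/(C_2j)$. Choose $j$ sites of $B$ independently and uniformly. With probability $1-o(1)$ they are distinct and form a sparse set.

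Put $\bar D=V^{-1}\sum_xD_x$, and note that $D_x\le n$. Averaging Proposition 3.3 over the chosen sites and using Jensen's inequality gives $\mathbb E(1+\tau)^{j\bar D}\le2^j+o(1)$. Hence, for $n_0$ large,
$$\mathbb P[\bar D>\delta n/2]\le2^{1+h}e^{-\delta hn/(4C_2)}+o(1)\le2e^{-c/u}+o(1).$$

Suppose that $\bar D\le\delta n/2$ and that $B$ is not bad. By Lemma 3.2 and (4.2), $D\le\delta nV$, so all dead circuits have been revealed. Safe sites are rich, so at least $nV$ backbone edges lie in marked circuits.

If no circuit has more than $unL^d$ edges, there must then be at least $1/(2u)$ marks. Given $\mathcal G$, the number of marks is binomial with mean at most $dhn=1/(6u)$. By Chernoff's bound, this has probability at most $e^{-1/(6u)}$. ∎

### 4.2. An upper bound on the local density

We return to the Bose gas. Divide $\Lambda$ into unit cubes, called *cells*, indexed by $(\mathbb Z/L\mathbb Z)^d$. Let $n_Q$ be the number of particles in the cell $Q$.

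**Lemma 4.1.** *Let $\langle\cdot\rangle$ be the Gibbs state of $\mathsf K=H-\sum_i\phi(x_i)$, where $0\le\phi\le\phi_0$. Then $\langle n_Q\rangle\le C(\phi_0)/\lambda$ for all cells $Q$.*

*Proof.* We use the energy–entropy inequality [Se]. For an annihilation operator $a=a(g)$ with $g$ smooth, put
$$F(s)=\operatorname{Tr}\big(e^{-(\beta-s)\mathsf K}a^*e^{-s\mathsf K}a\big)\big/\operatorname{Tr}e^{-\beta\mathsf K}.$$
The function $F$ is a positive combination of exponentials, so it is log-convex. With $\nu=\langle a^*a\rangle$, we have $F(0)=\nu$, $F(\beta)=\nu+\|g\|^2$ and $F'(0)=\langle a^*[a,\mathsf K]\rangle$. Thus, for every $y\ge0$,
$$\beta\langle a^*[a,\mathsf K]\rangle\le\nu\log(1+\|g\|^2/\nu)\le y\nu+e^{-y}\|g\|^2. \tag{4.3}$$

Let $Q$ be a cell at which $\langle n_Q\rangle$ takes its maximum $\bar n$. Let $0\le\chi\le1$ be a smooth function of fixed shape, equal to $1$ on $Q$ and supported in the adjoining cells. Apply (4.3) with $g=L^{-d/2}\chi e^{ik\cdot x}$ and $y=\beta|k|^2$, and sum over all wave vectors $k$ of the torus. The sums converge because $v$ and $\phi$ are bounded and $\mathsf K$ and $N$ have finite moments.

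Let $\varrho$ be the one-particle density matrix. After division by $\beta$, we obtain
$$\operatorname{Re}\operatorname{tr}\big(\chi^2(-\Delta-\phi)\varrho\big)+\lambda\Big\langle\sum_{i\ne j}\chi(x_i)^2v(x_i-x_j)\Big\rangle\le\operatorname{tr}\big(\chi(-\Delta)\chi\varrho\big)+C.$$
Since $\operatorname{Re}\big(\chi^2(-\Delta)\big)=\chi(-\Delta)\chi-|\nabla\chi|^2$, the interaction term is at most $C(\phi_0)\bar n+C$.

Now split $Q$ into a bounded number of cubes so small that $v$ is bounded below on their difference sets. By Cauchy–Schwarz, the interaction term is at least $\lambda(c\bar n^2-C\bar n)$. Comparing the two bounds proves the lemma. ∎

A *bond* $b=(Q,Q')$ is a pair of cells with $Q'=Q+\mathbf e_i$ for some $i$. Fix $r\ge10(R+d)$ with $d\pi^2/r^2\le\mu/8$. Let $\mathcal R_b^0\subset\mathcal R_b\subset\mathcal R_b^+$ be the cubes concentric with $Q$ of sides $r$, $2r$ and $3r$. Let $X_b$ and $Y_b$ be the total times spent by all legs in $\mathcal R_b$ and in $\mathcal R_b^+$, respectively.

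For any set $\mathcal B$ of bonds,
$$\mathbb E\exp\Big(\sum_{b\in\mathcal B}Y_b\Big)\le e^{C|\mathcal B|/\lambda}. \tag{4.4}$$
Indeed, $f=\sum_{b\in\mathcal B}1_{\mathcal R_b^+}$ is bounded by a constant. The left side of (4.4) is the ratio of the partition functions with chemical potentials $\mu+f$ and $\mu$. Differentiate its logarithm along $\mu+sf$ and apply Lemma 4.1.

### 4.3. Legs that connect neighbouring cells

Let $Q^\circ$ be the cube of side $1/2$ concentric with $Q$. A leg is *local in $Q$* if it stays in $Q$ and has both endpoints in $Q^\circ$. For $b=(Q,Q')$, a *$b$-pattern* is a triple of consecutive legs, of which the first is local in $Q$ and the third is local in $Q'$.

Let $I_b$ be the number of $b$-patterns, so that $I_b\le Y_b/\beta$. A superscript $\ell$ on $I_b$ or $X_b$ restricts the count to cycles of length at most $\ell$.

Fix a set $\mathcal B$ of bonds and put $t_0=\beta\mu/8$. For $0\le t\le t_0$, let $\mathbb P_t$ be the probability measure proportional to $\exp(-t\sum_{b\in\mathcal B}I_b)\,\mathbb P$.

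**Lemma 4.2.** *For every bond $b$ and every $\ell\le\infty$,*
$$\mathbb E_t\big[I_b^{\ell+5}e^{-2\bar v\lambda Y_b}\big]\ge c\,\mathbb E_t\big[X_b^\ell\,e^{-8\bar v\lambda Y_b}\big].$$

*Proof.* We replace one leg by six. Fix $s\le\beta/2$. For a leg $\omega$ with $x=\omega(s)\in\mathcal R_b$, let $s'$ be its first exit time after $s$ from the unit ball around $x$, with $s'=\beta$ if there is none. The *outer part* of $\omega$ is its restriction to $[0,s]\cup[s',\beta]$.

A *detour* is a chain of six distinct consecutive legs, viewed as a path $\gamma$ on $[0,6\beta]$, with the following properties:

- $x=\gamma(s)\in\mathcal R_b$ and $|\gamma(s+5\beta)-x|<1$;
- during $[s,s+5\beta]$, the path stays within distance $2$ of $\mathcal R_b$;
- its second, third and fourth legs form a $b$-pattern.

Its outer part is defined in the same way, using the first exit from the ball after time $s+5\beta$ and shifting the last piece back by $5\beta$.

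Fix the two endpoints. We claim that the image of $W^{6\beta}$ on detours, under passage to the outer part, dominates $c$ times the image of $W^\beta$ on legs with $\omega(s)\in\mathcal R_b$.

By positivity of Dirichlet heat kernels, the permitted pieces $\gamma|_{[s,s+5\beta]}$ have an endpoint density of at least $c$ on the ball. By the strong Markov property, it remains to compare two Brownian motions in the ball, one started uniformly and one at the centre. Both are stopped at the exit time or at time $\beta-s\in[\beta/2,\beta]$.

For both motions, the exit point is uniform and independent of the exit time. From the centre, the exit time has a bounded density. From the uniform distribution, its density is positive and decreasing, by the eigenfunction expansion. If there is no exit, both endpoint densities are comparable to the first Dirichlet eigenfunction. This proves the claim.

In (2.1), contracting a chain of six legs to one leg is a bijection between permutations, and the factorials match after summing over labels. Expected sums over detours and over single legs are therefore integrals against the same measure on the remaining legs. When a leg is replaced by a detour with the same outer part:

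- the factor $e^{\beta\mu N}$ increases;
- the sum of the $U_{ij}$ increases by at most $6\bar vY_b+15\bar v\beta$;
- at most eight patterns are created, and $Y_b$ increases by at most $6\beta$;
- the length of the cycle increases by five.

Each pattern belongs to at most one detour. Hence
$$\mathbb E_t\big[I_b^{\ell+5}e^{-2\bar v\lambda Y_b}\big]\ge c\,\mathbb E_t\big[\#\{i:\omega_i(s)\in\mathcal R_b,\ i\text{ in a cycle of length}\le\ell\}\,e^{-8\bar v\lambda Y_b}\big].$$
For $s>\beta/2$, use the same construction with the leg run backwards. Integrating over $s$ finishes the proof. ∎

**Lemma 4.3.** *For small $\lambda$, we have $\mathbb EX_b\ge c/\lambda$ and*
$$\mathbb E\exp\Big(-t_0\sum_{b\in\mathcal B}I_b\Big)\le e^{-c|\mathcal B|/\lambda}.$$

*Proof.* By Jensen's inequality and (4.4), with sums over $\mathcal B$,
$$\mathbb E_t\sum Y_b\le\log\mathbb E_te^{\sum Y_b}\le\log\mathbb Ee^{\sum Y_b}+t\,\mathbb E\sum I_b\le C|\mathcal B|/\lambda .$$
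So, for each $t$, at least half of the bonds in $\mathcal B$ satisfy $\mathbb E_tY_b\le C_3/\lambda$. Fix such a bond.

The measure (2.1) describes a gas of closed loops, in which loops of $k$ legs have intensity $k^{-1}e^{\beta\mu k}\int dx\,W^{k\beta}_{x,x}$. Take $k=\lfloor\lambda^{-1/2}\rfloor$ and consider loops contained in $\mathcal R_b^0$. Their total intensity is at least $k^{-1}e^{7\beta\mu k/8}$, by the choice of $r$.

Adding one such loop increases the sum of the $U_{ij}$ by at most $k\bar vX_b+k^2\bar v\beta$, and creates at most $k$ patterns. Put $\epsilon_0=\beta\mu/(8\bar v)$. For small $\lambda$, the Mecke formula shows that the expected number of these loops under $\mathbb P_t$ is at least
$$k^{-1}e^{\beta\mu k/2}\,\mathbb P_t[X_b\le\epsilon_0/\lambda].$$
Their number is also at most $Y_b/(k\beta)$. Therefore
$$\mathbb P_t[X_b\le\epsilon_0/\lambda]\le e^{-\beta\mu k/2}\frac{C_3}{\beta\lambda}\le\frac14$$
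for small $\lambda$. Taking $t=0$ and using translation invariance gives the first claim.

With $\mathbb P_t$-probability at least $1/2$, we have both $X_b>\epsilon_0/\lambda$ and $Y_b\le4C_3/\lambda$. Lemma 4.2 with $\ell=\infty$ then gives $\mathbb E_tI_b\ge c/\lambda$. The second claim follows from
$$-\log\mathbb Ee^{-t_0\sum I_b}=\int_0^{t_0}\mathbb E_t\sum I_b\,dt.\qquad ∎$$

### 4.4. Construction of the multigraph

Let $q(x,y)$ be the Dirichlet heat kernel of a cell at time $\beta$. On $Q^\circ\times Q^\circ$ it lies between positive constants $q_0$ and $q_1$.

For pairs of legs of which at least one is local, we define a bound $\bar U_{ij}\ge U_{ij}$.

- If $\omega_i$ is local in $Q$ and $\omega_j$ is not local, let $\bar U_{ij}=\bar U_{ji}$ be $\bar v$ times the time that $\omega_j$ spends within distance $R$ of $Q$.
- If they are local in $Q$ and $Q'$, let $\bar U_{ij}=\bar v\beta\,1_{\{\operatorname{dist}(Q,Q')\le R\}}$.

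This bound depends on a local leg only through its cell.

Given the configuration, make the following independent choices. *Accept* each local leg $\omega_i$ with probability $q_0/q(x_i,x_{\sigma(i)})$. *Tie* each of the above pairs with probability $1-e^{-\lambda(\bar U_{ij}-U_{ij})}$. A leg is *free* if it is local, accepted and not tied to any other leg.

Let $F$ be the set of indices of free legs. Condition on $N$, the points $x_i$, the set $F$, the restriction of $\sigma$ to the complement of $F$, and the non-free legs with their acceptances and ties.

In the joint weight, a pair involving a free leg contributes $e^{-\lambda\bar U_{ij}}$, which depends on that leg only through its cell. Integrating out a free leg then gives the factor $q_0$, wherever in $Q^\circ$ it ends. Consequently, *in each cell $\sigma$ is a uniform bijection from the free starting points to the free endpoints, independently for different cells.*

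Define a multigraph $\mathcal G$ on the cells as follows. From the endpoint of each free leg, follow the non-free legs, possibly none, until the start of a free leg is reached. Draw an edge between the corresponding cells.

The multigraph $\mathcal G$ is balanced and is determined by the conditioning, and $\sigma$ induces a uniform pairing on it. Each circuit corresponds to a cycle of $\sigma$ with at least as many legs as the circuit has edges.

For $b=(Q,Q')$, let $J_b$ be the number of edges from $Q$ to $Q'$. Then $J_b\le Y_b/\beta$. Every $b$-pattern whose first and third legs are free gives its own such edge. A leg local in $Q$ or $Q'$ satisfies $\sum_j\bar U_{ij}\le\bar vY_b$. Given the configuration, a $b$-pattern therefore yields an edge with probability at least
$$(q_0/q_1)^2e^{-2\bar v\lambda Y_b}. \tag{4.5}$$

**Lemma 4.4.** *For small $\lambda$, the multigraph $\mathcal G$ satisfies (2.2) with $n=\lfloor c_*/\lambda\rfloor$ and $\eta=e^{-c/\lambda}$, where $c_*>0$ is a constant.*

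*Proof.* Choose $C_4$ large and $c_1$ small. Call a bond *regular* if $Y_b\le C_4/\lambda$ and $I_b\ge c_1/\lambda$. By (4.4) and Lemma 4.3, each of the two conditions fails simultaneously on a given set $\mathcal B$ with probability at most $e^{-c|\mathcal B|/\lambda}$.

Now condition on a configuration in which all bonds of $\mathcal B$ are regular. Select $m=\lfloor c_1/\lambda\rfloor$ patterns for each bond, and let $S$ count the selected patterns whose first and third legs are free. By (4.5), $S$ has mean at least $c_2m|\mathcal B|$.

The variable $S$ is a function of independent Bernoulli variables, namely the relevant acceptances and ties. Each changes $S$ by at most $4$, and their success probabilities sum to at most $Cm|\mathcal B|$. So the Doob martingale of $S$ has bounded increments and predictable variance at most $Cm|\mathcal B|$.

Freedman's inequality [Fr] states that a martingale with increments bounded by $a$ and predictable variance at most $w$ falls by $s$ with probability at most $\exp(-s^2/(2w+2as))$. It gives
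$$\mathbb P\big[S\le c_2m|\mathcal B|/2\big]\le e^{-c|\mathcal B|/\lambda}.$$
For $c_*$ small, this bounds the probability that all bonds of $\mathcal B$ are regular and have $J_b<n$.

If no site of $A$ is rich, each site of $A$ has a bond with $J_b<n$. At least a third of these bonds violate the first regularity condition, or at least a third violate the second, or at least a third are regular. A union bound over the choices gives the estimate $3(2d)^{|A|}e^{-c|A|/\lambda}$, which proves the lemma. ∎

### 4.5. Proof of Theorem 2.1

By translation invariance,
$$\mathbb EX_b^\ell=\beta(2r)^dL^{-d}\,\mathbb E[N_\ell]\quad\text{for all }\ell\le\infty. \tag{4.6}$$
Part (a) follows from this identity, (4.4) and Lemma 4.3.

For small $\lambda$, Lemma 4.4 allows us to apply Theorem 2.2 to $\mathcal G$, with $n$ of order $1/\lambda$ and $\eta n\le C$. Part (c) is then immediate from Theorem 2.2(b).

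For part (b), choose the backbone uniformly among the available edges, independently of the pairing. Fix $b=(Q,Q')$ and put $\ell=\varepsilon L^d$. Let $J_b^{\ell+5}$ count the edges from $Q$ to $Q'$ that belong to cycles of $\sigma$ of length at most $\ell+5$.

Let $G$ be the event that $Q$ is rich and $Y_b\le C_4/\lambda$. By (4.4), Lemma 4.4 and Cauchy–Schwarz, $\mathbb E[Y_b1_{G^c}]\le C$. Lemma 4.2 with $t=0$ and (4.5) now give
$$\mathbb EX_b^\ell\le C\,\mathbb E\big[X_b^\ell e^{-8\bar v\lambda Y_b}\big]+C\le C\,\mathbb EJ_b^{\ell+5}+C\le C\,\mathbb E\big[J_b^{\ell+5}1_G\big]+C .$$

On $G$, each edge from $Q$ to $Q'$ is selected for the backbone with probability $n/J_b\ge c$. The last expectation is therefore at most $C$ times the expected number of backbone edges of $b$ in circuits with at most $\ell+5$ edges.

Average over the $L^d$ translates of $b$ and apply Theorem 2.2(a) with $2\varepsilon$ in place of $\varepsilon$. For large $L$, this gives $\mathbb EX_b^\ell\le C(1+\varepsilon)$. By (4.6), part (b) follows. ∎
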